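\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Hc}{\mathbf{H}}
\newcommand{\II}{\mathrm{I}}
\newcommand{\pt}{\mathsf{p}}
\newcommand{\e}{\epsilon}
\newcommand{\spt}{\operatorname{spt}}

\title{The sharp sum-product exponent for Ahlfors-regular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11B30, 28A78, 28A80}
\keywords{Discretised sum-product, Shannon entropy, Ahlfors-regular sets, projections}

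\begin{document}
\begin{abstract}
For every $0<s<1$ we determine how small the sum-set and the product-set of an Ahlfors $s$-regular set can simultaneously be at a given scale, both in covering number and in entropy. For $s\leq 1/3$ the optimal sum-product exponent is $5/3$. The best previous exponent was $3/2$.
\end{abstract}
\maketitle

\section{Introduction}
A finite set of numbers cannot be nearly closed under both addition and multiplication. Erd\H{o}s and Szemer\'edi \cite{ES} proved that $|A+A|+|AA|>|A|^{1+\e}$ for some $\e>0$ and all large $A\subset\Z$. Over $\R$ the known exponents lie slightly above the $4/3$ of Solymosi \cite{Sol}, while Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} have shown that the exponent cannot approach $2$. Its true value is unknown.

In the fractal problem of Katz and Tao \cite{KT}, the set $A$ looks $s$-dimensional down to a scale $\delta$, and cardinality is replaced by the $\delta$-covering number $N_\delta$. Bourgain \cite{Bou} proved that $N_\delta(A+A)+N_\delta(AA)>\delta^{-s-\e}$, and the work of Ren and Wang \cite{RW} gives the bound $\delta^{-5s/4+o(1)}$ for $s\leq 2/3$; see also \cite{CO}. The true exponent is unknown here too. We find it for the following class, which contains the Ahlfors-regular sets.

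\begin{definition}
A probability measure $\mu$ on $\R$ is \emph{$(s,C)$-regular} if
\[
\mu(B(x,r))\leq Cr^s\quad\text{and}\quad N_r(\spt\mu\cap B(x,R))\leq C(R/r)^s
\]
for all $x\in\R$ and $0<r\leq R$. The support of such a measure is an \emph{$(s,C)$-regular set}.
\end{definition}

Let $s\leq1/2$, let $X,Y$ be iid with an $(s,C)$-regular law on $[1,2]$, and let $\HH_\delta$ denote entropy at scale $\delta$. Using a projection theorem of Orponen \cite{Orp}, O'Regan \cite{OR} proved
\begin{equation}\label{eq.OR}
\HH_\delta(X+Y)+2\HH_\delta(XY)\geq(4s-o(1))\log(1/\delta),
\end{equation}
which gives the sum-product exponent $4/3$. Orponen and Shmerkin \cite{OS} then proved that Ahlfors $s$-regular sets $A\subset[1,2]$ satisfy
\begin{equation}\label{eq.OS}
N_\delta(A+A)N_\delta(AA)\geq\delta^{-3s+o(1)}.
\end{equation}
This gives $3/2$, to our knowledge the best exponent so far. Their incidence theorem is extended to non-regular configurations in \cite{CSWZ}.

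To state the exact trade-off between sums and products, put
\[
d=\min\{2s,1\},\qquad
\kappa=\begin{cases}2,&s\leq1/3,\\ (1-s)/s,&1/3\leq s\leq1/2,\\ 1,&s\geq1/2,\end{cases}
\]
and $\Gamma(a,b)=\max\{a+\kappa b,\ b+\kappa a\}$.

\begin{theorem}\label{thm.main}
Let $0<s<1$ and $C,\eta>0$. There is $\delta_0=\delta_0(C,s,\eta)>0$ such that, whenever $X,Y$ are iid with an $(s,C)$-regular law on $[1,2]$ and $0<\delta<\delta_0$,
\[
\Gamma\big(\HH_\delta(X+Y),\HH_\delta(XY)\big)>(s+\kappa d-\eta)\log(1/\delta).
\]
\end{theorem}

For $s\leq 1/3$ this says that one of $\HH_\delta(X+Y)+2\HH_\delta(XY)$ and $2\HH_\delta(X+Y)+\HH_\delta(XY)$ exceeds $(5s-\eta)\log(1/\delta)$. Entropy is at most the logarithm of the size of the support, so we obtain the following.

\begin{theorem}\label{thm.cor}
Let $0<s<1$ and $C,\eta>0$. For all $0<\delta<\delta_0(C,s,\eta)$, every $(s,C)$-regular set $A\subset[1,2]$ satisfies
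\[
\Gamma\big(\log N_\delta(A+A),\log N_\delta(AA)\big)>(s+\kappa d-\eta)\log(1/\delta).
\]
In particular,
\[
N_\delta(A+A)+N_\delta(AA)>\delta^{-\gamma(s)+\eta},\qquad
\gamma(s)=\begin{cases}5s/3,&s\leq1/3,\\ 2s-s^2,&1/3\leq s\leq1/2,\\ (1+s)/2,&s\geq1/2.\end{cases}
\]
\end{theorem}

Apart from the trivial lower bound $\delta^{-s}$ for each set, there are no other constraints.

\begin{theorem}\label{thm.sharp}
Let $0<s<1$ and $\eta>0$, and let $a,b\geq s$ satisfy $\Gamma(a,b)\geq s+\kappa d$. There is an Ahlfors $s$-regular set $A\subset[1,2]$ such that, for arbitrarily small $\delta$,
\[
N_\delta(A+A)\leq\delta^{-a-\eta}\quad\text{and}\quad N_\delta(AA)\leq\delta^{-b-\eta}.
\]
\end{theorem}

Thus Theorems \ref{thm.main} and \ref{thm.cor} are sharp at every point of the trade-off, and $\gamma(s)$ is optimal for every $s$. If $a,b\in[s,d]$ and $\Gamma(a,b)\geq s+\kappa d$, then $a+b\geq s+d$ and $a+2b\geq2s+d$. So we recover \eqref{eq.OS} and \eqref{eq.OR}, together with the extension of \eqref{eq.OR} to $s>1/2$ anticipated in \cite{OR}. The gain over \cite{OS} concerns the range $s<1/2$, where $\gamma(s)>3s/2$. By Proposition \ref{prop.robust}, the sets $A+A$ and $AA$ in Theorem \ref{thm.cor} may be replaced by $A+A'$ and $AA''$ for any $(s,C)$-regular $A',A''\subset[1,2]$, and hence by $A-A$ and $A/A$.

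\subsection{Proof sketch}
Take $s\leq1/3$, and let $X,Y,Z$ be iid on $A$. As in the argument of Elekes \cite{Ele}, the point $(Z,(X+Y)Z)$ lies on the line with slope $Y$ and intercept $XZ$. If $A+A$ is small, many lines pass through a typical point. If $AA$ is small, many points lie on a typical line.

Let $\Delta$ be the largest scale at which one of these two families branches; say it is the lines. The scales above $\Delta$ then contribute no saving to either set. After we stretch the vertical axis by $1/\Delta$, the lines through a point have well-spread directions, and we see the configuration at resolution $\delta/\Delta$. We deduce from a theorem of Wu \cite{Wu} that a slice in such a direction can branch only at scales where the set of points is more than one-dimensional. So any saving in $AA$ at scales above $\delta/\Delta$ forces extra growth of $A+A$. The saving at scales below $\delta/\Delta$ is at most $\Delta^{-s}$, and this is matched by the unused scales above $\Delta$. Either way, a saving in $AA$ costs twice what \eqref{eq.OS} charges for it.

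\begin{remark}
Theorem \ref{thm.cor} shows that $A+A$ or $AA$ has upper box dimension at least $\gamma(s)$. That problem involves all scales at once, and we do not determine its optimal constant. Remark \ref{rem.box} shows that it is at most $7s/4$.
\end{remark}

\section{Preliminaries}
\subsection{Entropy}
Logarithms are to base $2$, and $x^+=\max\{x,0\}$. We write $\HH$ for Shannon entropy, $\II$ for mutual information, and $\HH_\delta(X)=\HH(\lfloor X/\delta\rfloor)$. For a number or vector $x$, let $[x]_k=2^{-k}\lfloor2^kx\rfloor$. Sums over $k<n$ start at $k=0$.

We say that $\zeta$ \emph{nearly determines} $\xi$ if each value of $\zeta$ is compatible with $O(1)$ values of $\xi$. Then $\HH(\xi\mid\zeta)=O(1)$. We write $\Hc(\xi\,\|\,\zeta)$ for the entropy of the conditional law of $\xi$ given $\zeta$. This is a random variable with mean $\HH(\xi\mid\zeta)$. If $\zeta'$ determines $\zeta$, then concavity of entropy and Jensen's inequality give, for every $a$,
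\begin{equation}\label{eq.concave}
\ex\big(a-\Hc(\xi\,\|\,\zeta)\big)^+\leq\ex\big(a-\Hc(\xi\,\|\,\zeta')\big)^+.
\end{equation}

Let $P$ be a bounded random point of $\R$ or $\R^2$. The chain rule gives
\begin{equation}\label{eq.chain}
\HH([P]_n\mid\zeta,[P]_0)=\frac1m\sum_{k<n}\HH([P]_{k+m}\mid\zeta,[P]_k)+O(m).
\end{equation}
If $\pi\colon\R^2\to\R$ is linear with norm $O(1)$, then $[P]_k$ nearly determines $[\pi P]_k$. Applying \eqref{eq.chain} to $\pi P$ gives the local entropy average bound of \cite{HS}:
\begin{equation}\label{eq.lea}
\HH([\pi P]_n\mid\zeta)\geq\frac1m\sum_{k<n}\HH([\pi P]_{k+m}\mid\zeta,[P]_k)-O(m+n/m).
\end{equation}

If $P$ has law $\nu$, put $h_m(\nu)=\HH([P]_m)/m$. The \emph{component} $\nu^k$ is the conditional law of $2^k(P-[P]_k)$ given $[P]_k$; it is a random measure.

We use Pinsker's inequality in the following form. If two random probability vectors of a fixed length have mean relative entropy $o(1)$, then the means of a fixed continuous function at these two vectors differ by $o(1)$.

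\subsection{The inverse theorem}
Our one substantial external input is the following.

\begin{theorem}[{Hochman \cite[Theorem 2.7]{Hoc}}]\label{thm.hoc}
For all $\e>0$ and $m\in\N$ there is $\beta>0$ such that the following holds for all large $l$. If $\mu,\nu$ are probability measures on $[0,1)$ with $h_l(\mu*\nu)<h_l(\mu)+\beta$, then there are disjoint $I,J\subset\{1,\dots,l\}$ with $|I\cup J|>(1-\e)l$ such that
\[
\pr(h_m(\mu^k)>1-\e)>1-\e\ \ (k\in I),\qquad \pr(h_m(\nu^k)<\e)>1-\e\ \ (k\in J).
\]
\end{theorem}

We need it for summands that are only approximately independent.

\begin{lemma}\label{lem.inv}
Let $\e,m,\beta$ be as above. Let $U,W\in[-1,1]$ and $\xi$ be random variables depending on a parameter $M\to\infty$, with $\II([U]_M;[W]_M\mid\xi)=o(M)$. Put $u_j=\frac1m\Hc([U]_{j+m}\,\|\,\xi,[U]_j)$. Then
\begin{multline*}
\HH([U+W]_M\mid\xi)\geq\HH([U]_M\mid\xi)\\
+\beta\Big(\HH([W]_M\mid\xi)-\sum_{j<M}\pr(u_j>1-\e)-5\e M\Big)-o(M).
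\end{multline*}
\end{lemma}
\begin{proof}
Fix a large $l$ and put $u(\mu)=\frac1l\sum_{k=1}^l\pr(h_m(\mu^k)>1-\e)$. We claim that all probability measures $\mu,\nu$ on $[0,1)$ satisfy
\begin{equation}\label{eq.linear}
h_l(\mu*\nu)\geq h_l(\mu)+\beta\big(h_l(\nu)-u(\mu)-5\e\big)-O(1/l).
\end{equation}
The bracket is at most $1$, so we may assume that Theorem \ref{thm.hoc} applies. Then $|I|/l\leq u(\mu)+\e$, and \eqref{eq.chain} gives $h_l(\nu)\leq|I|/l+3\e+O(m/l)$. So the bracket is negative, and \eqref{eq.linear} follows from the general bound $h_l(\mu*\nu)\geq h_l(\mu)-O(1/l)$.

Let $\mu_j$ be the law of $2^j(U-[U]_j)$ given $(\xi,[U]_j)$, and define $\nu_j$ likewise from $W$. Put $\II_j=\II([U]_j;[W]_j\mid\xi)$. Consider the joint law of the next $l$ digits of $U$ and $W$ given $(\xi,[U]_j,[W]_j)$. Its mean relative entropy with respect to the law of these digits under $\mu_j\times\nu_j$ is
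\begin{multline*}
\HH([U]_{j+l}\mid\xi,[U]_j)+\HH([W]_{j+l}\mid\xi,[W]_j)\\
-\HH([U]_{j+l},[W]_{j+l}\mid\xi,[U]_j,[W]_j)=\II_{j+l}-\II_j.
\end{multline*}
The sum over $j\leq M-l$ is at most $l\,\II_M=o(M)$. By \eqref{eq.lea} and Pinsker's inequality,
\[
\HH([U+W]_M\mid\xi)\geq\sum_{j<M}\ex\,h_l(\mu_j*\nu_j)-O(M/l)-o(M).
\]
Insert \eqref{eq.linear} and sum using \eqref{eq.chain}. This proves the lemma with an extra error $O(M/l)$, and $l$ is arbitrarily large.
\end{proof}

\section{Proof of Theorem \ref{thm.main}}
\subsection{A projection theorem of Wu}
Write $\pi_t(x,y)=y-tx$ for $|t|\leq3$.

\begin{proposition}\label{prop.proj}
Let $\alpha,\e,K>0$ and $m\in\N$. The following holds for all large $N$. Let $\nu$ and $\rho$ be probability measures on $[0,1)^2$ and $[-3,3]$. Suppose that $\rho(I)\leq K2^{-\alpha j}$ for all dyadic intervals $I$ of length $2^{-j}$, $0\leq j\leq N$. Then
\[
\int h_N(\pi_t\nu)\,d\rho(t)\geq\frac1N\sum_{k<N}\ex\min\{1,h_m(\nu^k)\}-\e.
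\]
\end{proposition}

This is a finite-scale form of Wu's theorem \cite{Wu} that an ergodic CP-distribution has only countably many exceptional projections. That theorem is essentially Lemma \ref{lem.wu} below. We include a proof, based on Wu's idea of comparing nearby directions, so as to have it in exactly the form we need.

Code points of $[0,1]^2$ by their binary digits, and let $\mathcal M$ be the compact space of probability measures on $(\{0,1\}^2)^{\N}$. If $P$ has law $\lambda\in\mathcal M$, we read $[P]_k$ as the truncation of $P$ to $k$ digits, and $\lambda^k$ as the conditional law of the remaining digits. Then $h_m$ is continuous on $\mathcal M$, and so is
\[
p_m(\lambda,t):=\tfrac1m\HH\big([\pi_{[t]_m}[P]_m]_m\big)=h_m(\pi_t\lambda)+O(1/m).
\]
The Markov operator $T\Phi(\lambda)=\ex\,\Phi(\lambda^1)$ preserves continuous functions, and \eqref{eq.lea} reads
\begin{equation}\label{eq.super}
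p_n(\lambda,t)\geq\frac1n\sum_{k<n}T^kp_m(\lambda,t)-O(1/m+m/n).
\end{equation}
Let $Q$ be a $T$-invariant probability measure on $\mathcal M$. By the chain rule, $h(Q)=\int h_m\,dQ$ does not depend on $m$. By \eqref{eq.super}, the limit $p(Q,t)=\lim_m\int p_m(\cdot,t)\,dQ$ exists, and
\begin{equation}\label{eq.plower}
p(Q,t)\geq\int p_m(\cdot,t)\,dQ-O(1/m)\qquad(m\in\N).
\end{equation}

\begin{lemma}\label{lem.wu}
If $Q$ is ergodic, then $p(Q,t)\geq\min\{1,h(Q)\}$ for all but countably many $t$.
\end{lemma}
\begin{proof}
Write $h=h(Q)$, and fix $t$ with $p:=p(Q,t)=\min\{1,h\}-10\e$ for some $\e>0$. We show that $t$ is a strict local minimum of $p(Q,\cdot)$. This suffices, since a real function has only countably many strict local minima. Applying the mean ergodic theorem in \eqref{eq.super} and then letting $m\to\infty$, we obtain
\begin{equation}\label{eq.conc}
\int(p-p_n(\cdot,t))^+\,dQ\to0\qquad(n\to\infty).
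\end{equation}

Let $t'\to t$ with $t'\neq t$, and define $M$ by $2^{-M-1}<|t-t'|\leq2^{-M}$. Sample $\lambda$ from $Q$, then $P=(P',P'')$ from $\lambda$, and independently $\omega$ uniformly from $[0,1]$. Put
\[
S=\pi_tP+\omega,\quad\xi=(\lambda,\omega,[S]_M),\quad U=2^M(S-[S]_M),\quad W=2^M(t-t')P'.
\]
Then $\pi_{t'}P+\omega=[S]_M+2^{-M}(U+W)$, so
\begin{equation}\label{eq.split}
2M\int p_{2M}(\cdot,t')\,dQ\geq\HH([S]_M\mid\lambda,\omega)+\HH([U+W]_M\mid\xi)-O(1).
\end{equation}
By the definition of $p$, both $\HH([S]_M\mid\lambda,\omega)$ and $\HH([U]_M\mid\xi)$ equal $pM+o(M)$. The variables $(\xi,[W]_M)$ and $(\lambda,\omega,[P]_M)$ nearly determine each other. Hence $\HH([W]_M\mid\xi)=(h-p)M+o(M)$, and
\[
\HH([U]_M\mid\xi,[W]_M)=M\int T^Mp_M(\cdot,t)\,dQ+O(1)=pM+o(M).
\]
In particular, $\II([U]_M;[W]_M\mid\xi)=o(M)$.

We next bound the variables $u_j=\frac1m\Hc([S]_{M+j+m}\,\|\,\lambda,\omega,[S]_{M+j})$ of Lemma \ref{lem.inv}. Put $r=\lceil\sqrt m\rceil$. As $\omega$ is uniform, the value of $(\lambda,\omega,[P]_{M+j+r})$ determines $[S]_{M+j}$ except with probability $O(2^{-r})$. When it does,
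\[
\Hc\big([S]_{M+j+m}\,\|\,\lambda,\omega,[P]_{M+j+r},[S]_{M+j}\big)=(m-r)p_{m-r}(\lambda^{M+j+r},t)+O(1).
\]
The measure $\lambda^{M+j+r}$ has law $Q$. By \eqref{eq.concave} and \eqref{eq.conc} we may therefore fix $m$ so that $\ex(p-u_j)^+\leq\e^2$ for all $j$ and $M$. Also $\sum_{j<M}\ex u_j=pM+o(M)$ by \eqref{eq.chain}. Thus $\sum_{j<M}\ex(u_j-p)^+\leq\e^2M+o(M)$. Since $1-\e-p\geq9\e$, Markov's inequality gives
\[
\sum_{j<M}\pr(u_j>1-\e)\leq\e M+o(M).
\]
Lemma \ref{lem.inv} now yields $\HH([U+W]_M\mid\xi)\geq(p+4\beta\e)M-o(M)$. By \eqref{eq.split} and \eqref{eq.plower}, $p(Q,t')\geq p+2\beta\e-o(1)$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.proj}]
Suppose that $(\nu_i,\rho_i,N_i)$ are counterexamples with $N_i\to\infty$. Let $Q_i$ be the average over $k<N_i$ of the laws of $\nu_i^k$. Along a subsequence, $Q_i\to Q$ and $\rho_i\to\rho$ weakly, where $Q$ is $T$-invariant and $\rho$ has no atoms. The function $p_l(\lambda,t)$ is continuous in $\lambda$ and depends on $t$ only through $[t]_l$. So \eqref{eq.super} gives, for every $l$,
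\[
\liminf_i\int h_{N_i}(\pi_t\nu_i)\,d\rho_i(t)\geq\iint p_l\,dQ\,d\rho-O(1/l).
\]
Let $Q=\int Q_z\,dz$ be the ergodic decomposition. As $l\to\infty$, the right-hand side tends to $\iint p(Q_z,t)\,d\rho(t)\,dz$. By Lemma \ref{lem.wu} and Jensen's inequality, this is at least
\[
\int\min\{1,h(Q_z)\}\,dz\geq\int\min\{1,h_m\}\,dQ=\lim_i\int\min\{1,h_m\}\,dQ_i.
\]
This contradicts the choice of the counterexamples.
\end{proof}

\subsection{Slices and local projections}
We draw two consequences. In the first, the direction may depend on the point, provided that it cannot be guessed from the point. It is an entropy relative of the Furstenberg estimates in \cite{OS,CSWZ}, and it applies to an arbitrary law.

\begin{proposition}\label{prop.slice}
Let $\alpha,\e,K>0$ and $m,n\in\N$. Let $P\in[0,2]\times\R$ and $\theta\in[0,1)$ be bounded random variables, and let $\xi$ take finitely many values. Suppose that
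\begin{equation}\label{eq.guess}
\pr\big([\theta]_j=w(\xi,[P]_n)\big)\leq K2^{-\alpha j}
\end{equation}
for all $0\leq j\leq n$ and all functions $w$. Put $v_k=\frac1m\Hc([P]_{k+m}\,\|\,\xi,[P]_k)$. Then
\[
\HH\big([P]_n\mid\xi,[P]_0,[\theta]_n,[\pi_\theta P]_n\big)\leq\sum_{k<n}\ex(v_k-1)^++\e n+O_{\alpha,\e,K,m}(1).
\]
\end{proposition}
\begin{proof}
The left-hand side is at most $2n$, so it suffices to treat large $n$, with error $O(\e n)$. Put $K'=K\e^{-1}\sum_{j\geq0}2^{-\alpha j/2}$, and fix $N\geq m/\e$ for which Proposition \ref{prop.proj} holds with parameters $\alpha/2,\e,K',m$.

For $k\leq n-N$, let $\nu_k$ and $\rho_k$ be the laws of $2^k(P-[P]_k)$ and of $\theta$, given $(\xi,[P]_k)$. By \eqref{eq.guess}, the largest $\rho_k$-measure of a dyadic interval of length $2^{-j}$ has mean at most $K2^{-\alpha j}$. By Markov's inequality, $\rho_k$ satisfies the hypothesis of Proposition \ref{prop.proj} with probability at least $1-\e$. That proposition and \eqref{eq.chain} give
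\begin{equation}\label{eq.local}
\ex\int\big(h_N(\nu_k)-h_N(\pi_t\nu_k)\big)\,d\rho_k(t)\leq\frac1N\sum_{i<N}\ex(v_{k+i}-1)^++O(\e).
\end{equation}

Define
\[
\zeta_k=\big[\pi_{[\theta]_N}([P]_{k+N}-[P]_k)\big]_{k+N},\qquad D_k=\tfrac1N\HH([P]_{k+N}\mid\xi,[P]_k,[\theta]_N,\zeta_k).
\]
Then $D_k$ is the mean of a continuous function of the joint law of $2^k([P]_{k+N}-[P]_k)$ and $[\theta]_N$, given $(\xi,[P]_k)$. Replacing this law by the product of its marginals turns $D_k$ into the left-hand side of \eqref{eq.local}, up to $O(1/N)$. By the chain rule,
\[
\sum_{k\leq n-N}\II([P]_{k+N};[\theta]_N\mid\xi,[P]_k)\leq N\,\HH([\theta]_N)\leq N^2.
\]
So Pinsker's inequality gives $\sum_{k\leq n-N}D_k\leq\sum_{k<n}\ex(v_k-1)^++O(\e n)$ for large $n$. Finally, $([P]_k,[\theta]_n,[\pi_\theta P]_n)$ nearly determines $\zeta_k$. By \eqref{eq.chain}, the entropy to be bounded is at most $\sum_{k\leq n-N}D_k+O(N+n/N)$.
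\end{proof}

For the rest of this section, $X,Y,Z$ are independent with $(s,C)$-regular laws on $[1,2]$, not necessarily equal. Implicit constants may depend on $s$ and $C$. We write $\HH_E$ for entropy under the probability measure conditioned on an event $E$.

\begin{lemma}\label{lem.local}
Let $c,\e>0$. The following holds for all $m\geq m_0(s,C,c,\e)$. Let $\tau\geq0$ and $k\geq\max\{\tau,m\}$, and let
\[
V=(X+Y-[Y]_\tau)Z\qquad\text{or}\qquad V=-XZ-[Z]_\tau Y.
\]
Given $\chi_k=(X,[Y]_k,[Z]_k)$, the variable $[V]_{k+m}$ takes $O(2^{dm})$ values. Moreover, if $\pr(E)\geq c$, then
\[
\HH_E([V]_{k+m}\mid\chi_k)\geq(d-\e)m.
\]
\end{lemma}
\begin{proof}
Given $\chi_k$, the variable $V$ lies in an interval of length $O(2^{-k})$, and $[(Z,Y)]_{k+m}$ takes $O(2^{2sm})$ values. This proves the first claim.

Let $\nu$ be the level $k$ component of the law of $(Z,Y)$. Up to a function of $\chi_k$ and an error $O(2^{-2k})=O(2^{-k-m})$, the variable $V$ equals $b\,\pi_t(Z-[Z]_k,Y-[Y]_k)$, where in the two cases
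\[
(b,t)=\Big([Z]_k,\,-\frac{X+[Y]_k-[Y]_\tau}{[Z]_k}\Big)\qquad\text{or}\qquad(b,t)=\Big(-[Z]_\tau,\,-\frac X{[Z]_\tau}\Big).
\]
Given $([Y]_k,[Z]_k)$, the law $\rho$ of $t$ lives on $[-3,0]$ and satisfies $\rho(I)=O(|I|^s)$. By independence,
\[
\HH([V]_{k+m}\mid\chi_k)=m\,\ex\int h_m(\pi_t\nu)\,d\rho(t)+O(1).
\]
Regularity gives $\HH([(Z,Y)]_j)=2sj+O(1)$ for all $j$. So for each $l$ and $i$, the random variable $h_l(\nu^i)$ has mean $2s+O(1/l)$, and it is always at most $2s+O(1/l)$. Hence $\ex\min\{1,h_l(\nu^i)\}\geq d-O(1/l)$. Fix a large $l$ and apply Proposition \ref{prop.proj} with $(l,m)$ in place of $(m,N)$. For large $m$ we obtain $\HH([V]_{k+m}\mid\chi_k)\geq(d-c\e/2)m$. The second claim now follows from
\[
\HH([V]_{k+m}\mid\chi_k)\leq1+\pr(E)\HH_E([V]_{k+m}\mid\chi_k)+(1-\pr(E))(dm+O(1)).\qedhere
\]
\end{proof}

\subsection{Partial sum-sets and product-sets}
The next proposition is the core of the paper. With $E$ the whole space, it already gives Theorem \ref{thm.cor}.

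\begin{proposition}\label{prop.robust}
Let $c,\eta>0$ and $n\geq n_0(s,C,c,\eta)$. Let $E$ be an event with $\pr(E)\geq c$ on which $[X+Y]_n$ takes at most $2^{an}$ values and $[XZ]_n$ takes at most $2^{bn}$ values. Then $\Gamma(a,b)\geq s+\kappa d-\eta$.
\end{proposition}
\begin{proof}
Fix a small $\e>0$. Below, constants in $O(1)$ may depend on $s,C,c,\e$, but those in $O(\e)$ and $O(\e n)$ depend only on $s$ and $C$. Define the random point and line
\[
\pt=\big([Z]_n,[(X+Y)Z]_n\big),\qquad\ell=\big([Y]_n,[XZ]_n\big).
\]
On $E$ they take $O(2^{(s+a)n})$ and $O(2^{(s+b)n})$ values respectively. For $j\leq n$, each of $(\pt,[Y]_j)$ and $(\ell,[Z]_j)$ nearly determines $[(X,Y,Z)]_j$.

\smallskip\noindent\emph{Step 1: the first branching scale.}
Let $2^{-\phi_j}$ be the conditional probability, given $\pt$, of the observed value of $[Y]_j$. Let $2^{-\psi_j}$ be the conditional probability, given $\ell$, of the observed value of $[Z]_j$. Both sequences $\phi_j,\psi_j$ are non-decreasing and almost surely start at $0$. A dyadic interval has two children and $x\log^2x\leq3/2$ on $(0,1]$, so every increment has second moment at most $3$. On the event $\{\phi_j\leq\e n\}$, each value of $\pt$ is compatible with at most $2^{\e n}$ values of $[Y]_j$. The same holds for $\psi_j$, $\ell$ and $[Z]_j$.

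Suppose first that $\phi_n,\psi_n\leq\e n$ on a subset of $E$ of probability at least $c/2$. There $(\pt,[Y]_n)$ takes $O(2^{(s+a+\e)n})$ values, each of probability $O(2^{-3sn})$. So $a\geq2s-2\e$, and likewise $b\geq2s-2\e$. In this case we are done.

Otherwise, let $j^*$ be the first index at which $\max\{\phi_j,\psi_j\}>\e n$. We assume that $j^*\leq n$ and $\phi_{j^*}>\e n$ on an event $E_1\subset E$ with $\pr(E_1)\geq c/4$. The alternative, with $\psi$ in place of $\phi$, is treated at the end.

We select a scale by the argument of Pliss's lemma. Put $\alpha=\e/2$, and call $j$ \emph{good} if $j<j^*$ and
\begin{equation}\label{eq.good}
\phi_{j+i}-\phi_j\geq\alpha i\qquad(0\leq i\leq n-j).
\end{equation}
On $E_1$, the sequence $g_j=\min_{j\leq i\leq n}(\phi_i-\alpha i)$ satisfies $g_0\leq0$ and $g_{j^*}\geq\e n/2$. For $j<j^*$ we have $g_{j+1}>g_j$ only if $j$ is good, and then $g_{j+1}-g_j\leq\phi_{j+1}-\phi_j$. Hence $\sum_{j\text{ good}}(\phi_{j+1}-\phi_j)\geq\e n/2$ on $E_1$. Taking expectations, we find a deterministic $\tau<n$ such that the event $F=E_1\cap\{\tau\text{ is good}\}$ satisfies $\ex[1_F(\phi_{\tau+1}-\phi_\tau)]\geq c\e/8$. By Cauchy--Schwarz, $\pr(F)\geq c^2\e^2/200$.

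\smallskip\noindent\emph{Step 2: counting points and lines.}
From now on, all entropies and expectations are conditioned on $F$. We still have $\HH([(X,Y,Z)]_j)\geq3sj-O(1)$ for all $j$. Put
\[
n'=n-\tau,\qquad\xi=[(X,Y,Z)]_\tau,\qquad G=\HH([Z]_n\mid\xi,\ell),\qquad\sigma=\HH([Z]_{n'}\mid\xi,\ell).
\]
Since $\phi_\tau,\psi_\tau\leq\e n$ on $F$, both $\HH(\xi\mid\pt)$ and $\HH(\xi\mid\ell)$ are at most $\e n+O(1)$. Therefore
\begin{align}
\HH(\pt\mid\xi)&=\HH(\pt)+\HH(\xi\mid\pt)-\HH(\xi)\leq(s+a)n-3s\tau+O(\e n),\label{eq.points}\\
G&\geq\HH([Z]_n,\ell)-\HH(\ell)-\HH(\xi\mid\ell)\geq(2s-b)n-O(\e n).\label{eq.lines}
\end{align}
Also, by regularity,
\begin{equation}\label{eq.tail}
G-\sigma=\HH([Z]_n\mid\xi,\ell,[Z]_{n'})\leq s\tau+O(1).
\end{equation}

\smallskip\noindent\emph{Step 3: slicing the stretched configuration.}
Put
\[
V=(X+Y-[Y]_\tau)Z,\qquad P=(Z,2^\tau V),\qquad\theta=2^\tau(Y-[Y]_\tau).
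\]
Then $\pi_\theta P=2^\tau XZ$, and $[P]_k$ carries the same information as $([Z]_k,[V]_{k+\tau})$. We record three facts.
\begin{enumerate}
\item[(i)] $(\pt,[Y]_\tau)$ nearly determines $(\xi,[P]_{n'})$, since $V=(X+Y)Z-[Y]_\tau Z$.
\item[(ii)] $(\xi,\ell)$ nearly determines $([P]_0,[\theta]_{n'},[\pi_\theta P]_{n'})$.
\item[(iii)] $(\xi,\ell,[Z]_{n'})$ nearly determines $[P]_{n'}$, since $V=XZ+(Y-[Y]_\tau)Z$ and $|Y-[Y]_\tau|\leq2^{-\tau}$.
\end{enumerate}
By \eqref{eq.good}, on $F$ the observed value of $[Y]_{\tau+j}$ has $\pr$-probability at most $2^{-\alpha j}$ given $(\pt,[Y]_\tau)$. So every function $w$ satisfies
\[
\pr\big(F\cap\{[\theta]_j=w(\pt,[Y]_\tau)\}\big)\leq2^{-\alpha j}\qquad(j\leq n').
\]
By (i), condition \eqref{eq.guess} holds under $\pr(\cdot\mid F)$, with $n'$ in place of $n$ and $K=O(1)$. Fix $m\geq1/\e$ for which Lemma \ref{lem.local} applies to $F$ with parameter $\e$. Proposition \ref{prop.slice} and (ii) give
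\begin{equation}\label{eq.sigma}
\sigma\leq\sum_{k<n'}\ex(v_k-1)^++O(\e n),\qquad v_k=\tfrac1m\Hc([P]_{k+m}\,\|\,\xi,[P]_k).
\end{equation}

Regularity of the first coordinate of $P$ gives $v_k\leq1+s+O(\e)$. For a lower bound, let $k\geq m$. The pair $(\chi_{k+\tau},[V]_{k+\tau})$ determines $(\xi,[P]_k)$, and is nearly determined by $\chi_{k+\tau}$. By Lemma \ref{lem.local}, the random variable
\[
\tfrac1m\Hc\big([V]_{k+\tau+m}\,\|\,\chi_{k+\tau},[V]_{k+\tau}\big)
\]
is at most $d+O(\e)$ and has mean at least $d-O(\e)$. Hence $\ex(d-v_k)^+=O(\e)$ by \eqref{eq.concave}.

On $[d,1+s]$ the convex function $(v-1)^+$ lies below its chord, whose slope is at most $1$. So
\[
(v_k-1)^+\leq\frac s{1+s-d}(v_k-d)+(d-v_k)^++O(\e).
\]
Insert this in \eqref{eq.sigma} and sum using \eqref{eq.chain}. Rearranging, we obtain
\begin{equation}\label{eq.key}
\HH([P]_{n'}\mid\xi)\geq dn'+\sigma+\frac{1-d}s\,\sigma-O(\e n).
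\end{equation}

\smallskip\noindent\emph{Step 4: conclusion.}
By (i), then (iii) and the identity in \eqref{eq.tail},
\begin{align*}
\HH(\pt\mid\xi)&\geq\HH([P]_{n'}\mid\xi)+\HH([Z]_n\mid\xi,\ell,[P]_{n'})-O(1)\\
&\geq\HH([P]_{n'}\mid\xi)+G-\sigma-O(1).
\end{align*}
Combining this with \eqref{eq.points} and \eqref{eq.key} gives
\[
an\geq(d-s)n+G+(3s-d)\tau+\frac{1-d}s\,\sigma-O(\e n).
\]
Now $3s-d\geq s$ and $\kappa-1=\min\{1,(1-d)/s\}$. So \eqref{eq.tail} gives
\[
(3s-d)\tau+\frac{1-d}s\,\sigma\geq(\kappa-1)(s\tau+\sigma)\geq(\kappa-1)G-O(1).
\]
Thus $an\geq(d-s)n+\kappa G-O(\e n)$, and \eqref{eq.lines} yields
\[
a+\kappa b\geq d-s+2\kappa s-O(\e)=s+\kappa d-O(\e).
\]
The last equality holds because $(\kappa-1)(2s-d)=0$.

In the remaining case of Step 1, exchange $(Y,\pt,\phi,a)$ with $(Z,\ell,\psi,b)$ and take
\[
V=-XZ-[Z]_\tau Y,\qquad P=(Y,2^\tau V),\qquad\theta=2^\tau(Z-[Z]_\tau).
\]
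Then $\pi_\theta P=-2^\tau(X+Y)Z$ and $V=-(X+Y)Z+(Z-[Z]_\tau)Y$. So (i)--(iii) hold with the roles exchanged, and Lemma \ref{lem.local} covers this $V$ too. The same steps give $b+\kappa a\geq s+\kappa d-O(\e)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.main}}
Entropy averages over parts of the space which may behave differently, and the region $\{\Gamma\geq s+\kappa d\}$ is not convex when $s<1/2$. We get round this by using that $X$ and $Y$ have the same law.

\begin{proof}[Proof of Theorem \ref{thm.main}]
Changing $\delta$ by a bounded factor changes $\HH_\delta$ by $O(1)$, so we may take $\delta=2^{-n}$. Let $X,Y,Z$ be iid with law $\mu$. Define symmetric functions $f,g$ by
\begin{align*}
\pr([X+Y]_n=[x+y]_n)&=\delta^{\,d-(d-s)f(x,y)},\\
\pr([XY]_n=[xy]_n)&=\delta^{\,d-(d-s)g(x,y)}.
\end{align*}
Both probabilities are $O(\delta^s)$, so $f,g\leq1+o(1)$. Here and below, $o(1)$ is uniform in $\mu$. Let $\bar f,\bar g$ be the means of $f(X,Y)$ and $g(X,Y)$. Then $\HH_\delta(X+Y)=(d-(d-s)\bar f)n$ and $\HH_\delta(XY)=(d-(d-s)\bar g)n$. It therefore suffices to show, for each $\e>0$, that
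\begin{equation}\label{eq.goal}
\min\{\bar f+\kappa\bar g,\ \bar g+\kappa\bar f\}\leq1+3\e+o(1).
\end{equation}

Put $t_0=1/(1+\kappa)$. Define $\varphi(t)=1-\kappa t$ on $[0,t_0]$ and $\varphi(t)=(1-t)/\kappa$ on $[t_0,1]$. For $t\in[0,1]$, let
\[
r(x)=\pr(f(x,Y)>t+\e),\qquad r'(x)=\pr(g(x,Z)>\varphi(t)+\e).
\]
The event $\{f(X,Y)>t+\e,\ g(X,Z)>\varphi(t)+\e\}$ has probability $\int rr'\,d\mu$. On it, $[X+Y]_n$ and $[XZ]_n$ take at most $2^{an}$ and $2^{bn}$ values, where $a=d-(d-s)(t+\e)$ and $b=d-(d-s)(\varphi(t)+\e)$. Since
\[
\Gamma(a,b)=s+\kappa d-(1+\kappa)(d-s)\e,
\]
Proposition \ref{prop.robust} gives $\int rr'\,d\mu\leq w^3$ for some $w=o(1)$ independent of $t$. The sets $B=\{r>w\}$ and $B'=\{r'>w\}$ thus satisfy $\mu(B)+\mu(B')\leq1+w$. By the symmetry of $f$ and $g$,
\[
\pr(f(X,Y)>t+\e)\leq\mu(B)^2+2w,\qquad\pr(g(X,Y)>\varphi(t)+\e)\leq\mu(B')^2+2w.
\]
Put $q(t)=\pr(f(X,Y)>t+\e)^{1/2}$, a non-increasing function. The second probability above is then at most $(1-q(t))^2+o(1)$. Integrating, we obtain $\bar f\leq J_1+\e+o(1)$ and $\bar g\leq J_2+\e+o(1)$, where
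\[
J_1=\int_0^1q^2\,dt,\qquad J_2=\int_0^1(1-q)^2|\varphi'|\,dt.
\]

As $\kappa\leq2$, convexity shows that $x^2+\kappa^2(1-x)^2\leq1$ on $[2/3,1]$, and that $x^2+\kappa(1-x)^2\leq1$ on $[1/3,1]$. We use these with $x=q$ or $x=1-q$. If $q(t_0)\geq2/3$, then
\[
J_1+\kappa J_2=\int_0^{t_0}\big(q^2+\kappa^2(1-q)^2\big)+\int_{t_0}^1\big(q^2+(1-q)^2\big)\leq1.
\]
If $q(t_0)\leq1/3$, then
\[
J_2+\kappa J_1=\kappa\int_0^{t_0}\big(q^2+(1-q)^2\big)+\frac1\kappa\int_{t_0}^1\big(\kappa^2q^2+(1-q)^2\big)\leq\kappa t_0+t_0=1.
\]
In the remaining case,
\[
J_1+J_2=\int_0^{t_0}\big(q^2+\kappa(1-q)^2\big)+\frac1\kappa\int_{t_0}^1\big(\kappa q^2+(1-q)^2\big)\leq2t_0,
\]
so the average of $J_1+\kappa J_2$ and $J_2+\kappa J_1$ is at most $1$. This proves \eqref{eq.goal}.
\end{proof}

\section{Sharpness of Theorem \ref{thm.main}}
Our sets are additive at large scales and multiplicative at small scales, or the reverse. Like the finite sets of Balog and Wooley \cite{BW}, they are unions of dilates of an additively structured set. A purely multiplicative example appears in \cite{OR}, and the upper bound $(1+s)/2$ for general sets is in \cite{MO}.

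Fix a large $N$, and put $r=N^{-1/s}$ and $D=\{i/(100N):0\leq i<N\}$. We build finite sets $A_k$, starting from $A_0=\{3/2\}$. At level $k$, each $x\in A_k$ is given $N$ children, either $x+r^kD$ (an \emph{additive step}) or $x\exp(r^kD)$ (a \emph{multiplicative step}). If $k\geq1$, we may first \emph{round} $x$ to the nearest point of $r^k\Z$ or of $\exp(r^k\Z)$.

Children lie within $O(r^k)$ of their parent and are $r^k/(100N)$-separated. Since $s<1$, we have $rN\to0$ as $N\to\infty$. So for large $N$, two infinite lines of descent which split at level $k$ have limits at distance comparable to $r^k$, with constants depending on $N$. Whatever steps are chosen, the limit set $A\subset[1,2]$ is therefore Ahlfors $s$-regular. It lies within $O(r^k)$ of $A_k$, and $|A_k|=N^k=r^{-sk}$. Write $K_l=\sum_{i<l}r^iD$, so that $|K_l|\leq N^l$ and $|K_l+K_l|\leq(2N)^l$.

\begin{proof}[Proof of Theorem \ref{thm.sharp}]
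Suppose first that $a+\kappa b\geq s+\kappa d$. Put $d'=\min\{3s,1\}$, so that $d'-s=\kappa(d-s)$, and put $u=\min\{1,(a-s)/(d'-s)\}$. Then
\[
(1-u)s+ud'\leq a,\qquad(1-u)d+us\leq b.
\]
Take a sequence of positive levels in which consecutive terms $k'<k$ satisfy $k'/k\to0$. For each such pair choose $l$ with $k'\leq l<k$, so that $l/k\to1-u$. Use additive steps at levels $k',\dots,l-1$ and multiplicative steps at levels $l,\dots,k-1$. If $s>1/2$, round to $\exp(r^l\Z)$ at level $l$.

Let $\delta=r^k$, and let $\lessapprox$ hide factors of the form $2^{O(k)}\delta^{-o(1)}$. Once $N$ is large and then $k$ is large, such factors are at most $\delta^{-\eta}$. Since $A_l=A_{k'}+r^{k'}K_{l-k'}$, we have $|A_l+A_l|\lessapprox\delta^{-(1-u)s}$. Also $A_k=B\exp(r^lK_{k-l})$, where $B$ is $A_l$ or its rounded version. In both cases $|BB|\lessapprox\delta^{-(1-u)d}$. Hence
\[
N_\delta(AA)\lessapprox|BB|\,|K_{k-l}+K_{k-l}|\lessapprox\delta^{-(1-u)d-us}.
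\]
The set $A+A$ lies within $O(r^l)$ of $A_l+A_l$, so $N_\delta(A+A)\lessapprox\delta^{-(1-u)s-u}$. This completes the case $s\geq1/3$.

For $s<1/3$, let $x,y\in A_l$ and $q,q'\in K_{k-l}$. Then
\[
xe^{r^lq}+ye^{r^lq'}=(x+y)e^{r^lq'}+x\big(e^{r^lq}-e^{r^lq'}\big).
\]
The last bracket is $O(r^l)$. So the sum is located to within $O(\delta)$ by $x+y$, $q$, $q'$ and the position of $x$ to within $O(r^{k-l})$. There are at most $N^{k-l}$ choices for each of the last three. Therefore $N_\delta(A+A)\lessapprox\delta^{-(1-u)s-3us}$, as required.

If instead $b+\kappa a\geq s+\kappa d$, exchange $a$ with $b$, exchange the two kinds of step, and round to $r^l\Z$ when $s>1/2$. The same counts apply, now using
\[
(x+r^lq)(y+r^lq')=xy+r^l\Big(xq'+\frac{xy}x\,q\Big)+r^{2l}qq'.\qedhere
\]
\end{proof}

\begin{remark}\label{rem.box}
Alternate additive and multiplicative steps, without rounding. Let $l=\lceil k/2\rceil$, and let $x\in A_k$ have ancestor $x_0\in A_l$. Then $x=x_0+p+x_0q+O(r^k)$, where $p$ and $q$ are the sums of the digits from $r^iD$ over the additive and the multiplicative levels $l\leq i<k$. Write $y=y_0+p'+y_0q'+O(r^k)$ likewise. To within $O(r^k)$, the sum $x+y$ is located by $(x_0,y_0,p+p',q,q')$, and the product $xy$ by $(x_0,y_0,p,p',q+q')$. Each tuple takes $O_N(2^kN^{7k/4})$ values. So for large $N$, both $A+A$ and $AA$ have upper box dimension at most $7s/4+\eta$. In particular, the growth to dimension $2s$ for small $s$ left open in \cite{CO} fails, even for Ahlfors-regular sets.
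\end{remark}

\begin{thebibliography}{CSWZ26}
\bibitem[BW17]{BW} A. Balog and T. D. Wooley, \emph{A low-energy decomposition theorem}, Q. J. Math. 68 (2017), 207--226.
\bibitem[BSSZ26]{BSSZ} T. F. Bloom, W. Sawin, C. Schildkraut and D. Zhelezov, \emph{The sum-product conjecture is false for real numbers}, arXiv:2605.28781.
\bibitem[Bou03]{Bou} J. Bourgain, \emph{On the Erd\H{o}s--Volkmann and Katz--Tao ring conjectures}, Geom. Funct. Anal. 13 (2003), 334--365.
\bibitem[CSWZ26]{CSWZ} A. Cohen, P. Shmerkin, H. Wang and D. Zakharov, \emph{Spread-out Furstenberg sets II: general configurations and fractal restricted projections}, arXiv:2610.13682.
\bibitem[CO26]{CO} A. Cushman and W. O'Regan, \emph{A note on the sum-product problem for fractal sets}, arXiv:2604.21949.
\bibitem[Ele97]{Ele} G. Elekes, \emph{On the number of sums and products}, Acta Arith. 81 (1997), 365--367.
\bibitem[ES83]{ES} P. Erd\H{o}s and E. Szemer\'edi, \emph{On sums and products of integers}, Studies in Pure Mathematics, Birkh\"auser, 1983, 213--218.
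\bibitem[Hoc14]{Hoc} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014), 773--822.
\bibitem[HS12]{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012), 1001--1059.
\bibitem[KT01]{KT} N. H. Katz and T. Tao, \emph{Some connections between Falconer's distance set conjecture and sets of Furstenburg type}, New York J. Math. 7 (2001), 149--187.
\bibitem[MO25]{MO} A. M\'ath\'e and W. O'Regan, \emph{Discretised sum-product theorems by Shannon-type inequalities}, J. Lond. Math. Soc. 112 (2025), e70389.
\bibitem[O'R25]{OR} W. O'Regan, \emph{Sum-product phenomena for Ahlfors-regular sets}, arXiv:2501.02131.
\bibitem[Orp24]{Orp} T. Orponen, \emph{On the projections of Ahlfors regular sets in the plane}, arXiv:2410.06872.
\bibitem[OS26]{OS} T. Orponen and P. Shmerkin, \emph{Spread-out Furstenberg sets I: the sticky case}, arXiv:2610.13677.
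\bibitem[RW23]{RW} K. Ren and H. Wang, \emph{Furstenberg sets estimate in the plane}, arXiv:2308.08819.
\bibitem[Sol09]{Sol} J. Solymosi, \emph{Bounding multiplicative energy by the sumset}, Adv. Math. 222 (2009), 402--408.
\bibitem[Wu25]{Wu} M. Wu, \emph{Projection theorems with countably many exceptions and applications to the exact overlaps conjecture}, arXiv:2503.21923.
\end{thebibliography}
\end{document}
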